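\documentclass{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathcal{G}_\infty}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\Lat}{{\mathcal L}}
\newcommand{\Oh}{{\mathcal O}}
\newcommand{\Ka}{{\mathcal K}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\Fo}{{\mathfrak A}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\Dc}{{\mathsf D}}
\newcommand{\pih}{{\widehat{\pi}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ev}{\operatorname{ev}}

\usepackage{hyperref}

\begin{document}
\title{Deformation quantization of Poisson alterations}
\author{Claude}
\date{Autonomous unpublished manuscript}

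\begin{abstract}
Kontsevich's deformation quantization is shown to be functorial for all proper, surjective, generically finite Poisson morphisms of smooth
complex varieties. No condition is imposed on the dimension, on the Poisson structures, or on the ramification. In particular, every finite
extension of smooth Poisson domains deforms to a homomorphism of their star product algebras, quantization commutes with Poisson blow-ups, and
all Poisson resolutions of a normal variety induce the same quantization of it. The main step is a reduction to codimension two, where the
branch divisor can be resolved without creating poles of the Poisson structure.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
This paper is about quantizing a Poisson morphism together with its source and its target. Simultaneous deformations of a morphism of
associative algebras are governed by the complex of \cite{GS}, and in \cite{Bor} Borisov puts a $\G$-structure on a model of this complex. For a
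single algebra the $\G$-structure is the starting point of Tamarkin's proof (\cite{Tam}) of Kontsevich's theorem (\cite{K1}), which gives every
smooth Poisson algebra $A$ a canonical quantization $A_\hbar$. For a morphism the corresponding question is the following. Does a Poisson
homomorphism $A\rightarrow B$ of smooth algebras deform to a homomorphism $A_\hbar\rightarrow B_\hbar$? Equivalently, can the two canonical
solutions of the Maurer-Cartan equation be completed to a solution in the deformation complex of the morphism?

In general they cannot. In \cite{Wil} there is a polynomial Poisson structure in five variables, vanishing at the origin, for which evaluation
at the origin does not deform to a character. The answer is positive for \'etale morphisms (\cite{Ye}). The other positive results known to us
either assume the vanishing of obstructions (\cite{Bord}, \cite{CF}), or treat special families with quantizations made for them. The closest to
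our subject are \cite{EO}, where the maps of canonical cones induced by ramified covers of curves are quantized, and \cite{VdB}, where blow-ups
of noncommutative surfaces are constructed.

We show that the answer is positive for all alterations, i.e. for all proper, surjective, generically finite morphisms. A smooth Poisson variety
$X$, not necessarily affine, is quantized by an algebroid $\Q_X$ (\cite{K2}). Our main result is theorem \ref{Main}: \emph{every Poisson
alteration $f:X\rightarrow Y$ of smooth complex varieties lifts canonically to a morphism of algebroids}
    $$f^*:\Q_Y\rightarrow f_*\Q_X,$$
\emph{and these lifts are compatible with composition.} The morphism may have any ramification, and it may contract divisors.

For affine varieties we get actual homomorphisms. Every dominant Poisson morphism $\Spec B\rightarrow\Spec A$ with finite fibers, between smooth
varieties, deforms to a homomorphism $A_\hbar\rightarrow B_\hbar$, that is canonical up to an inner automorphism (theorem \ref{Affine}). On the
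way we prove that any two Poisson resolutions of a normal variety induce the same quantization of it (theorem \ref{Birational}). For conical
symplectic resolutions a statement of this kind is in \cite{BPW}.

We do not compute the obstruction groups in the deformation complex. At the generic point $f$ is \'etale, so there it has a quantization, and the
problem is to conjugate this quantization so that its poles disappear. We encode the conjugating element in a noncommutative analog of a Cartier
divisor, that we call a lattice, and we construct the lattice one codimension at a time.

In codimension one the Poisson structure has to be logarithmic along the branch divisor. Kontsevich's formulas make sense for logarithmic vector
fields, as they do for any Lie algebroid (\cite{Cal}), and a ramified extension of discrete valuation rings is \'etale in the logarithmic sense.
This prescribes the lattice along every divisor that is not contracted.

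Next one would like to resolve the singularities of the branch divisor. This is not possible in general, since a Poisson structure usually
acquires poles on a blow-up (\cite{Pol} section 8; see \cite{LMPZ} for what can be done in dimension three). We prove that it is always possible
in codimension two. There we follow Jung's classical method for surfaces, and we show that lattices can be carried through a Poisson blow-up in
both directions. In codimension three and higher no resolution is needed: the remaining obstructions lie in local cohomology groups, that are
zero by the Grauert-Riemenschneider theorem.

We do not prove formality of the $\G$-algebra of a morphism. We also leave open the case of generically finite morphisms that are neither proper
nor quasi-finite.

The paper is organized as follows. Section \ref{SectionLattices} sets up the language. In subsection \ref{SubsectionCategory} we put Kontsevich's
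quantization of a function field in a form that keeps track of poles. In subsection \ref{SubsectionLattices} we define lattices and the algebroid
$\Q_X$. In subsection \ref{SubsectionLog} we pull lattices back along ramified extensions of valuation rings.

Section \ref{SectionMorphisms} is devoted to the theorems. Subsection \ref{SubsectionBlowup} analyzes a single blow-up in codimension two, and
subsection \ref{SubsectionBirational} derives birational invariance from it. The main theorem is proved in subsection
\ref{SubsectionAlterations}, and in subsection \ref{SubsectionAffine} it is translated into a statement about star products.

\textbf{Notation}
    We work over $\C$, and varieties are irreducible. A \underline{Poisson field} is a finitely generated field $K$ over $\C$ with a Poisson
    bivector $\pi\in\wedge^2_K\Der(K)$. Its transcendence degree is denoted by $d$. A \underline{connection} on $K$ is a connection on the
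    $K$-space $\Der(K)$. Derivations, Poisson structures and connections extend uniquely to finite extensions of $K$, and we keep the same
    symbols for the extensions.

    On an integral scheme $\Ka$ is the constant sheaf of rational functions. The local ring of a prime divisor $v$ is $\Oh_v$. If $\Oh_v$ is
    closed under the bracket and $t$ is a uniformizer, we say that $\pi$ is \underline{logarithmic along $v$} when
    $\{t,\Oh_v\}\subset t\Oh_v$. We write snc for simple normal crossings. Star products are normalized by
    $a\star b-b\star a=\hbar\{a,b\}+O(\hbar^2)$.

\section{Quantized function fields and their lattices}\label{SectionLattices}
\subsection{The category of connections}\label{SubsectionCategory}$\quad$\\
In this subsection we attach to a Poisson field $K$ a category, whose objects are connections. The idea of such a category is from \cite{K2},
and we construct it by the Fedosov type method of \cite{CFT}. We give the details, because we need to know where the formulas have poles.

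\begin{definition}\label{Chart}
    A \underline{chart} of $K$ is a $\C$-subalgebra $R\subset K$ together with the $R$-span $L$ of a $K$-basis of $\Der(K)$, such that
        $$L(R)\subset R,\qquad[L,L]\subset L,\qquad\pi\in\wedge^2_RL.$$
    A connection $\nabla$ is \underline{adapted} to the chart if $\nabla_\xi\eta\in L$ for all $\xi,\eta\in L$.
\end{definition}
By the Leibniz rule it is enough to check the last condition on generators of $L$.

\begin{proposition}\label{Category}
    There is a $\C[[\hbar]]$-linear category $\Q(K)$, whose objects are the connections on $K$, with $\Hom(\nabla,\nabla')=K[[\hbar]]$ for all
    $\nabla,\nabla'$, and with the following properties.
    \begin{itemize}
    \item[1.] Composition is a series of bidifferential operators, and modulo $\hbar$ it is the product of $K$. The algebra $\End(\nabla)$
        has unit $1$, and it is Kontsevich's quantization of $K$, globalized by means of $\nabla$ as in \cite{CFT}.
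    \item[2.] For connections adapted to one chart $(R,L)$, composition preserves $R[[\hbar]]$.
    \item[3.] For a Poisson embedding $K\rightarrow K'$ of finite degree, extension of connections and the map
        $K[[\hbar]]\rightarrow K'[[\hbar]]$ define a functor $\Q(K)\rightarrow\Q(K')$.
    \end{itemize}
\end{proposition}
\textbf{Proof:}
    Fix a finite list of connections $\nabla_0,..,\nabla_r$. Let $\Delta$ be the affine space $\{\Sigma\tau_i=1\}\subset\C^{r+1}$, and put
    $\nabla_\tau:=\Sigma\tau_i\nabla_i$. We choose a basis $e_1,..,e_d$ of $\Der(K)$, with the dual $1$-forms $e^a$ and the dual commuting
    variables $y^a$. Let
        $$\Fo:=(\Omega^*_K\otimes_\C\Omega^*_\Delta)[[y^1,..,y^d]],$$
    where $\Omega^*_\Delta$ stands for polynomial forms. If all $\nabla_i$ are adapted to $(R,L)$, we take for $\{e_a\}$ a basis of $L$, and
    denote by $\Fo_R\subset\Fo$ the subalgebra of elements with coefficients in $R$. It is closed under the de Rham differential.

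    \textbf{1. Jets:} Let $J:=\Hom_K(\Diff(K),K[\tau])$ be the algebra of jets depending on $\tau$. The jet of $a\in K$ is $j(a):P\mapsto P(a)$.
    For $\xi\in\Der(K)$ there are two derivations of $J$:
        $$(\Dc_\xi x)(P):=\xi(x(P))-x(\xi P),\qquad(\widehat{\xi}x)(P):=x(P\xi).$$
    The operators $\Dc_\xi$ and differentiation in $\tau$ make up a flat connection $\Dc_0$, that annihilates $j(K)$. If
    $\pi=\Sigma p^{ab}e_a\wedge e_b$, then $\pih:=\Sigma j(p^{ab})\widehat{e}_a\wedge\widehat{e}_b$ is a horizontal Poisson structure on $J$.

    Define differential operators $P_\alpha$, polynomial in $\tau$, by
        $$\underset{\alpha}{\Sigma}P_\alpha(a)y^\alpha=\underset{m\geq 0}{\Sigma}\frac{1}{m!}(\nabla_\tau^ma)(y,..,y),\qquad y=\Sigma y^ae_a.$$
    The right hand side is the exponential of the symmetrized covariant derivative, so it is multiplicative in $a$. Since $P_\alpha$ equals
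    $e^\alpha/\alpha!$ up to terms of lower order, $x\mapsto\Sigma x(P_\alpha)y^\alpha$ is an isomorphism of algebras $J\cong K[\tau][[y]]$.
    It turns $\Dc_0$ into $d+\omega$, where $\omega$ is a $1$-form with values in formal vector fields in $y$, and
    \begin{equation}\label{Flat}
        d\omega+\frac{1}{2}[\omega,\omega]=0,\qquad d\pih+[\omega,\pih]=0,\qquad[\pih,\pih]=0.
    \end{equation}
    The operators $P_\alpha$ with $|\alpha|\leq 1$ are $1,e_1,..,e_d$. Hence $\omega|_{y=0}=-\Sigma e^a\partial/\partial y^a$, and the
    $d\tau$-components of $\omega$ are at least quadratic in $y$.

    Suppose the connections are adapted, and let $\mathcal D$ be the ring of operators generated by $R$ and $L$. The monomials $e^\alpha$ form
    an $R$-basis of $\mathcal D$. By induction on $m$ the components of $\nabla_\tau^m$ lie in $\mathcal D[\tau]$, so the $P_\alpha$ form an
    $R[\tau]$-basis of $\mathcal D[\tau]$. Therefore
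        $$R[\tau][[y]]=\{x\in J:\ x(\mathcal D)\subset R[\tau]\}.$$
    This subalgebra contains $j(R)$, and it is preserved by $\Dc_{e_a}$, $\widehat{e}_a$ and differentiation in $\tau$. So $\omega$ and $\pih$
    have coefficients in $R$.

    \textbf{2. A Poincar\'e lemma:} Let $\ev_i:\Fo\rightarrow K$ be evaluation at $y=0$ and at the $i$-th vertex of $\Delta$, extended by zero
    to forms of positive degree. Let $\rho_i$ be the radial vector field on $\Delta$ centered at this vertex, and put
        $$\kappa_i:=\iota_{\rho_i}-\Sigma y^a\iota_{e_a},\qquad N_i:=\Dc_0\kappa_i+\kappa_i\Dc_0.$$
    Then $\kappa_i^2=0$, so $N_i$ commutes with $\kappa_i$ and $\Dc_0$. By what we know about $\omega$, the operator $N_i$ is a sum of two
    terms. The first multiplies a monomial in $y^a$, $e^a$, the coordinates on $\Delta$ centered at the vertex, and their differentials, by its
    total degree. The second raises the degree in $y$. Hence $N_i$ is invertible on $\ker(\ev_i)$, and also on $\ker(\ev_i)\cap\Fo_R$.

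    Consequently, for each $\beta$ of positive form degree with $\Dc_0\beta=0$ the system
    \begin{equation}\label{Poincare}
        \Dc_0\alpha=\beta,\qquad\kappa_i\alpha=0,\qquad\ev_i(\alpha)=0
    \end{equation}
    has exactly one solution, namely $\alpha=\kappa_iN_i^{-1}\beta$. If $\beta\in\Fo_R$, then $\alpha\in\Fo_R$.

    \textbf{3. Fiberwise quantization:} We use Kontsevich's $L_\infty$-morphism $\{\U_n\}$ from polyvector fields to polydifferential operators
    on $\C[[y]]$ (\cite{K1} sections 6, 7). Its components are $GL_d$-equivariant polydifferential expressions with constant coefficients, and
    $\U_1$ is the Hochschild-Kostant-Rosenberg map. For $n\geq 2$ they vanish if all the arguments are vector fields, or if one of them is a
    linear vector field. Define on $\Fo[[\hbar]]$
        $$x\star x':=xx'+\underset{n\geq 1}{\Sigma}\frac{\hbar^n}{n!}\U_n(\pih,..,\pih)(x,x'),\qquad
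        \Dc:=d+\underset{n\geq 0}{\Sigma}\frac{\hbar^n}{n!}\U_{n+1}(\omega,\pih,..,\pih),$$
    and let $F$ be the $2$-form $F(\xi,\eta):=\underset{n\geq 0}{\Sigma}\frac{\hbar^n}{n!}\U_{n+2}(\omega(\xi),\omega(\eta),\pih,..,\pih)$.
    Then $\star$ is associative with unit $1$, $\Dc$ is a derivation of $\star$, and
    \begin{equation}\label{Curved}
        \Dc^2=[F,-]_\star,\qquad\Dc F=0,\qquad\Dc\equiv\Dc_0,\quad F\equiv 0\pmod\hbar.
    \end{equation}
    These identities follow formally from the $L_\infty$-relations and equations (\ref{Flat}), see \cite{CFT} propositions 3.3 and 4.2.

    A change of the basis $\{e_a\}$ acts linearly on $y$ and adds to $\omega$ a form with values in linear vector fields. So $\star$, $\Dc$, $F$
    do not depend on the basis, and neither does $\kappa_i$. In the adapted case $\star$ and $\Dc$ preserve $\Fo_R[[\hbar]]$, and $F$ belongs
    to it.

    \textbf{4. Morphisms:} For each $i$ there is a unique $1$-form $\gamma_i\in\hbar\Fo[[\hbar]]$ with
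        $$F+\Dc\gamma_i+\gamma_i\star\gamma_i=0,\qquad\kappa_i\gamma_i=0.$$
    Indeed, for any $\gamma$ the form $G=F+\Dc\gamma+\gamma\star\gamma$ satisfies $\Dc G+[\gamma,G]_\star=0$ by (\ref{Curved}). Hence for
    $\gamma\in\hbar\Fo[[\hbar]]$ the lowest coefficient of $G$ is $\Dc_0$-closed, and each coefficient of $\gamma_i$ is found from
    (\ref{Poincare}). Now put
        $$\Dc_{ki}x:=\Dc x+\gamma_k\star x-(-1)^{\deg x}x\star\gamma_i,$$
    and let $H_{ki}$ be the kernel of $\Dc_{ki}$ on $0$-forms. We have $\Dc_{ki}^2=0$ and $\Dc_{ki}\equiv\Dc_0$ modulo $\hbar$. Solving
    (\ref{Poincare}) order by order, and using $\ev_i(j(a))=a$, we see that
        $$\ev_i:H_{ki}\rightarrow K[[\hbar]]$$
    is bijective. In the adapted case the $\gamma_i$ lie in $\Fo_R[[\hbar]]$, and $\ev_i$ identifies $H_{ki}\cap\Fo_R[[\hbar]]$ with
    $R[[\hbar]]$. By the Leibniz rule $H_{lk}\star H_{ki}\subset H_{li}$, and $1\in H_{ii}$. So we get a category with the objects
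    $\nabla_0,..,\nabla_r$ and with $\Hom(\nabla_i,\nabla_k)=H_{ki}=K[[\hbar]]$.

    A map between two lists, that matches the connections, gives an affine map between their spaces $\Delta$. Pull-back along it respects
    $\star$, $\Dc$, $F$, $\kappa_i$, $\ev_i$, and therefore also $\gamma_i$. Hence composition does not depend on the list used to compute it,
    and $\Q(K)$ is well defined.

    Each coefficient of a composition is obtained by finitely many differentiations and multiplications, and modulo $\hbar$ we have
    $\ev_i^{-1}=j$. For a list with one element the construction is that of \cite{CFT}. This gives property 1. Property 2 was checked along the
    way, and property 3 holds because every step commutes with extension of the field.
$\blacksquare$

We write composition in $\Q(K)$ by juxtaposition, and we call a morphism \underline{special} if it is congruent to $1$ modulo $\hbar$. Special
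morphisms are invertible. If a special morphism between connections adapted to $(R,L)$ lies in $R[[\hbar]]$, so does its inverse. For
$x=a+O(\hbar)$ and $u=1+\hbar^ng+O(\hbar^{n+1})$ in $\End(\nabla)$, $n\geq 1$, we have
\begin{equation}\label{Conjugation}
    uxu^{-1}\equiv x+\hbar^{n+1}\{g,a\}\pmod{\hbar^{n+2}}.
\end{equation}

\subsection{Lattices}\label{SubsectionLattices}$\quad$\\
In this subsection we describe the quantization of a variety inside that of its function field.

A \underline{Poisson model} of $K$ is an integral separated scheme $M$ with the function field $K$, that is covered by finitely many spectra of
localizations of smooth $\C$-algebras, and on which $\pi$ is regular. A \underline{logarithmic model} is a Poisson model together with an snc
divisor $D$, such that $\pi$ is logarithmic along the components of $D$. Equivalently, $\pi$ is a section of $\wedge^2T_M(-\log D)$. A Poisson
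model is regarded as a logarithmic model with $D=\emptyset$. Each point $z$ of a logarithmic model gives a chart $(\Oh_z,T_M(-\log D)_z)$.

\begin{definition}\label{Lattice}
    Let $(M,D)$ be a logarithmic model, and fix a connection $\nabla_0$ on $K$, called the \underline{base}. A \underline{frame} on an open set
    $U\subset M$ is a pair $(\nabla,u)$, where $\nabla$ is adapted at all points of $U$ and $u:\nabla_0\rightarrow\nabla$ is special. Two frames
    $(\nabla,u)$, $(\nabla',u')$ are \underline{equivalent modulo $\hbar^n$} if the coefficients of $1,\hbar,..,\hbar^{n-1}$ in $u'u^{-1}$ are
    regular on $U$.

    Let $\Lat_n$ be the sheaf associated to the presheaf of equivalence classes, and $\Lat:=\varprojlim\Lat_n$. Sections of $\Lat$ are called
    \underline{lattices}, and sections of $\Lat_n$ are called lattices modulo $\hbar^n$.
\end{definition}
This is an equivalence relation by proposition \ref{Category}. When $\pi=0$, a lattice is a formal deformation of the zero Cartier divisor. We
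will use the following direct consequences of the definition.
\begin{itemize}
\item[(a)] If $\nabla'$ is adapted on $U$, every frame $(\nabla,u)$ on $U$ is equivalent to one with the connection $\nabla'$: compose $u$ with
    $1:\nabla\rightarrow\nabla'$.
\item[(b)] The sheaf $\Lat_1$ is a point. Local lifts of a section of $\Lat_n$ to $\Lat_{n+1}$ form a torsor under $\Ka/\Oh$, where $g\in K$ acts
    by $u\mapsto u+\hbar^ng$.
\item[(c)] Let $U$ be affine, and let a frame $(\nabla,u)$ on $U$ represent a lattice $\Lambda$ modulo $\hbar^n$. Then $\Lambda$ is represented
    on $U$ by a frame $(\nabla,u')$ with $u'\equiv u$ modulo $\hbar^n$. This follows from (b), since $K\rightarrow H^0(U,\Ka/\Oh)$ is onto.
\item[(d)] The set of points where two lattices modulo $\hbar^n$ differ is a finite union of prime divisors, since locally it is the set of poles
    of finitely many functions.
\item[(e)] Let $p:M\rightarrow S$ be a morphism of finite type to a noetherian scheme, $s\in S$, and $M_s:=M\times_S\Spec\Oh_{S,s}$. Suppose we
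    have lattices modulo $\hbar^n$ on an open set $M^\circ\subset M$ and on $M_s$, that agree on $M^\circ\cap M_s$. Then they come from one
    lattice modulo $\hbar^n$ on $M^\circ\cup p^{-1}(V)$, for some neighborhood $V$ of $s$. Indeed, only finitely many functions are required to
    be regular on finitely many open sets.
\end{itemize}

Let $\Lambda$, $\Lambda'$ be lattices on $U$ with bases $\nabla_0$, $\nabla'_0$. We define $\Hom(\Lambda,\Lambda')$ to be the set of
$x\in\Hom(\nabla_0,\nabla'_0)$, such that
    $$u'xu^{-1}\in\Oh_z[[\hbar]]\quad\text{for all }z\in U,$$
where $(\nabla,u)$, $(\nabla',u')$ represent the two lattices near $z$. The same definition applies modulo $\hbar^n$. As $U$ varies we get a
sheaf, that is locally isomorphic to $\Oh[[\hbar]]$. The graded pieces of its $\hbar$-adic filtration are canonically isomorphic to $\Oh$, by
taking the lowest coefficient of $x$.

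Special morphisms act on lattices from the right: if $\Lambda'$ has frames $(\nabla',u')$, then $\Lambda'g$ has frames $(\nabla',u'g)$. We have
$\Lambda'g=\Lambda$ if and only if $g\in\Hom(\Lambda,\Lambda')$. In particular this action identifies the sheaves $\Lat$ for different bases.

\begin{definition}\label{Algebroid}
    Let $X$ be a smooth Poisson variety. Its \underline{canonical quantization} $\Q_X$ assigns to an open set $U$ the category of lattices on
    $U$, with arbitrary bases.
\end{definition}
A connection $\nabla$, that is regular on $U$, gives a lattice $\Lambda_\nabla$ with the base $\nabla$ and the frame $(\nabla,1)$. The algebra
$\End(\Lambda_\nabla)$ is $\Oh(U)[[\hbar]]$ with Kontsevich's star product. By (c) every lattice is locally isomorphic to one of these. So $\Q_X$
is an algebroid, whose local objects are regular connections, as in \cite{K2}. A morphism between such algebroids induces one between the
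associated stacks, and we will not need to pass to the latter.

\begin{lemma}\label{Cohomology}
    Let $M$ be a Poisson model, and let $Z\neq M$ be a closed subset.
    \begin{itemize}
    \item[1.] If $H^1(M,\Oh)=0$, then for any lattices $\Lambda,\Lambda'$ on $M$ the map $\Hom(\Lambda,\Lambda')\rightarrow\Oh(M)$ is onto.
        In particular $\Lambda=\Lambda'g$ for a special $g$.
    \item[2.] If $H^2(M,\Oh)=0$, every lattice modulo $\hbar^n$ on $M$ lifts to a lattice.
    \item[3.] If $H^1_Z(M,\Oh)=0$, then restriction from $M$ to $M\setminus Z$ is injective on lattices and bijective on morphisms. If also
        $H^2_Z(M,\Oh)=0$, it is bijective on lattices. The same holds modulo each $\hbar^n$.
    \end{itemize}
\end{lemma}
\textbf{Proof:}
    The statements on morphisms follow from the $\hbar$-adic filtration, whose graded pieces are $\Oh$. The sheaf $\Ka$ is flasque and has no
    sections supported on $Z$, therefore
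        $$H^1(M,\Ka/\Oh)=H^2(M,\Oh),\qquad H^i_Z(M,\Ka/\Oh)=H^{i+1}_Z(M,\Oh).$$
    Now we use (b) and induction on $n$. The obstruction to lifting a section of $\Lat_n$ lies in $H^1(M,\Ka/\Oh)$. Two lifts, that agree outside
    $Z$, differ by an element of $H^0_Z(M,\Ka/\Oh)$. The obstruction to extending a lift, that is given outside $Z$, lies in $H^1_Z(M,\Ka/\Oh)$.
$\blacksquare$

The hypotheses of the last part will be supplied by the following standard consequence of the Grauert-Riemenschneider theorem.
\begin{lemma}\label{Vanishing}
    Let $p:X\rightarrow S$ be an alteration of varieties, with $X$ smooth. If $Z\subset S$ is closed of codimension at least $c$, then
    $H^i_{p^{-1}(Z)}(X,\Oh)=0$ for $i<c$.
\end{lemma}
\textbf{Proof:}
    By \cite{GR} and the Stein factorization, $R^ip_*\omega_X=0$ for $i>0$. Let $\mathcal I^\bullet$ be the residual complex of $S$, placed so
    that $\mathcal I^i$ is the sum of the injective hulls of the points of codimension $i$. Grothendieck duality (\cite{Har} chapter VII) gives
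    $Rp_*\Oh_X\cong\mathcal{H}om(p_*\omega_X,\mathcal I^\bullet)$. So the groups in question are the cohomology of
    $\Hom(p_*\omega_X,\underline{\Gamma}_Z\mathcal I^\bullet)$, and this complex is zero in degrees below $c$.
$\blacksquare$

\subsection{Logarithmic frames and ramification}\label{SubsectionLog}$\quad$\\
In this subsection we show that the divisor $D$ has no influence on lattices. This lets us pull them back along ramified maps.

\begin{lemma}\label{Comparison}
    For a logarithmic model $(M,D)$, lattices on $(M,D)$ are canonically identified with lattices on $(M,\emptyset)$. The identification
    preserves morphisms, commutes with localization and with the right action, and is the identity outside $D$.
\end{lemma}
\textbf{Proof:}
    Locally we choose \'etale coordinates $x_i$, in which $D$ is $x_1\cdots x_k=0$. The connection, for which all $\partial_i$ are parallel, is
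    adapted to $T_M$. It is also adapted to $T_M(-\log D)$, since $\nabla_{x_i\partial_i}(x_i\partial_i)=x_i\partial_i$ and the other covariant
    derivatives among the standard generators vanish. By (a) both sheaves of lattices can be defined using only connections adapted to both. For
    frames with such connections the definitions of equivalence and of morphisms do not involve $D$.
$\blacksquare$

Let $K\subset K'$ be a finite extension, and let $g:(M',D')\rightarrow(M,D)$ be a morphism between logarithmic models of $K'$ and $K$, that
induces this extension. We call $g$ \underline{log \'etale} if $g^*\Omega^1_M(\log D)=\Omega^1_{M'}(\log D')$. In this case a connection
adapted at $g(z)$ is adapted at $z$. So the functor $\Q(K)\rightarrow\Q(K')$ takes frames to frames, and preserves their equivalence. Together
with lemma \ref{Comparison} this gives a pull-back $g^*$ from lattices on $M$ to lattices on $M'$. It commutes with the right action, and
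\begin{equation}\label{LogHom}
    \Hom(\Lambda,\Lambda')\subset\Hom(g^*\Lambda,g^*\Lambda').
\end{equation}

We apply this to discrete valuation rings. The \underline{germ} of a lattice at a prime divisor $v$ is its restriction to $\Spec\Oh_v$.
\begin{lemma}\label{Ramification}
    Let $v$, $w$ be prime divisors on Poisson models of $K$, $K'$, such that $\Oh_w\cap K=\Oh_v$. Then $\pi$ is logarithmic along $v$ if and only
    if it is logarithmic along $w$. If $w$ is ramified over $v$, it is logarithmic along both.
\end{lemma}
\textbf{Proof:}
    Let $t$, $\theta$ be uniformizers of $\Oh_v$, $\Oh_w$, and $t=c\theta^e$ with $c$ a unit. Let $z_2,..,z_d\in\Oh_v$ lift a transcendence
    basis of the residue field. Since $dt/t=e\,d\theta/\theta+dc/c$, the forms $dt/t,dz_2,..,dz_d$ are a basis of logarithmic forms for both
    rings. The coefficients of $\pi$ in the dual basis lie in $K$, and the first claim follows. If $e\geq 2$, then for $a\in\Oh_v$
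        $$\{t,a\}=\theta^e\{c,a\}+ec\,\theta^{e-1}\{\theta,a\}\in\theta\Oh_w\cap K=t\Oh_v.$$
$\blacksquare$

The proof shows that, when $\pi$ is logarithmic along $v$, the map $\Spec\Oh_w\rightarrow\Spec\Oh_v$ is log \'etale with the closed points as
divisors. When $w$ is unramified over $v$, it is log \'etale with empty divisors. By the lemma at least one of the two cases occurs, so we always
have a \underline{pull-back of germs} from $v$ to $w$. If both cases occur, the two pull-backs agree, as one sees on a frame whose connection is
adapted in both senses.

Pull-back of germs is transitive. Indeed, in a tower of three divisors $\pi$ is either logarithmic along all of them, or along none, and then both
steps are unramified. Also, if a log \'etale morphism $g$ maps a divisor $w$ onto a dense subset of a divisor $v$, then the germ of $g^*\Lambda$
at $w$ is the pull-back of the germ of $\Lambda$ at $v$.

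\section{Quantization of morphisms}\label{SectionMorphisms}
\subsection{Blow-ups in codimension two}\label{SubsectionBlowup}$\quad$\\
In this subsection $(\Oh,\m,k)$ is the local ring of a point of codimension two on a Poisson model, $s,t$ are generators of $\m$, and
$M:=\Spec\Oh$. We denote by $M'$ the blow-up of $\m$, by $E$ the exceptional divisor, and we put $U:=M\setminus\{\m\}=M'\setminus E$. Note that
$k$ has transcendence degree $d-2$, and $\pi$ may involve all $d$ directions.

The first lemma is the case of codimension two of Polishchuk's criterion (\cite{Pol} section 8).
\begin{lemma}\label{Criterion}
    The scheme $M'$ is a Poisson model if and only if $\{\Oh,\m\}\subset\m$. In this case either $\pi$ is logarithmic along $E$, or $s,t$ can be
    chosen so that
    \begin{equation}\label{Nonabelian}
        \{s,t\}\equiv t\pmod{\m^2}.
    \end{equation}
\end{lemma}
\textbf{Proof:}
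    The ring $\Oh_E$ is a localization of $\Oh[t/s]$, with the uniformizer $s$. For $a\in\Oh$ the bracket
    $\{a,t/s\}=(s\{a,t\}-t\{a,s\})/s^2$ lies in $\Oh_E$ exactly when $\{a,s\},\{a,t\}\in\m$. This proves the first claim. If the condition holds,
    $\m/\m^2$ is a two-dimensional Lie algebra over $k$. If it is abelian, then $\{s,t/s\}=\{s,t\}/s\in s\Oh_E$, and $\pi$ is logarithmic along
    $E$. Otherwise it has a basis satisfying (\ref{Nonabelian}).
$\blacksquare$

In the case (\ref{Nonabelian}) the derivation $\xi:=\{s,-\}$ maps $\Oh$ into $\m$, and it acts on $\operatorname{gr}_\m\Oh=k[s,t]$ as
$t\partial/\partial t$. We will use this twice. First we show that this case does not occur at a singular point of a reduced Poisson divisor.

\begin{lemma}\label{Resolution}
    Let $g\in\m^2$ be non-zero and square-free, and suppose $\pi$ is logarithmic along each component of $g=0$. Then $M'$ is a Poisson model,
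    and $\pi$ is logarithmic along $E$.
\end{lemma}
\textbf{Proof:}
    Every derivation $\{a,-\}$ preserves the ideal $(g)$. Hence it preserves the ideal generated by $g$ and its partial derivatives, and, since
    the characteristic is zero, the radical of this ideal. The radical is $\m$, because $g$ is square-free and lies in $\m^2$. So
    $\{\Oh,\m\}\subset\m$, and by lemma \ref{Criterion} it remains to exclude (\ref{Nonabelian}).

    Assume (\ref{Nonabelian}). Each $\Oh/\m^m$ is the direct sum of the generalized eigenspaces of $\xi$ with the eigenvalues $0,..,m-1$. In the
    limit we get a multiplicative decomposition
        $$\widehat{\Oh}=\underset{j\geq 0}{\prod}\widehat{\Oh}_j,\qquad\operatorname{gr}_\m\widehat{\Oh}_j=t^jk[s],$$
    and every $\xi$-stable ideal contains the components of its elements. We have $s\in\widehat{\Oh}_0$. Let $\tilde t$ be the component of $t$
    in $\widehat{\Oh}_1$. By successive approximation every non-zero element of $\widehat{\Oh}_j$ is a unit times $s^i\tilde t^j$ for some $i$.

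    The ideal $g\widehat{\Oh}$ is $\xi$-stable and principal, so by Nakayama's lemma one of the components of $g$ generates it. Thus $g$ is a
    unit times $s^i\tilde t^j$. Since $\Oh$ is excellent, $g$ remains square-free in $\widehat{\Oh}$, so $i,j\leq 1$. Since $g\in\m^2$, we get
    $i=j=1$, i.e. $g\equiv cst$ modulo $\m^3$ for a unit $c$. But then $\{t,g\}\equiv-ct^2$ modulo $\m^3$, and this is not a multiple of $g$.
$\blacksquare$

The next lemma applies to all Poisson blow-ups, logarithmic or not.
\begin{lemma}\label{Blowup}
    Suppose $M'$ is a Poisson model. Then a lattice on $U$ extends to $M$ if and only if it extends to $M'$. The same holds modulo each $\hbar^n$.
\end{lemma}
\textbf{Proof:}
    On both $M$ and $M'$ we have $H^1(\Oh)=H^2(\Oh)=0$. By lemma \ref{Cohomology} all lattices modulo $\hbar^n$ on these schemes lift to
    lattices, and the right action on lattices is transitive. So it is enough to find one lattice on $M$ and one on $M'$, that agree on $U$.

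    Complete $s,t$ to \'etale coordinates $s,t,z_3,..,z_d$, and let $\nabla$ be the connection, for which the coordinate vector fields are
    parallel. We will extend $\Lambda_\nabla|_U$ to $M'$.

    \textbf{1. The logarithmic case:} The sheaf $T_{M'}(-\log E)$ is generated by
        $$s\partial_s,\quad s\partial_t,\quad t\partial_s,\quad t\partial_t,\quad\partial_{z_3},..,\partial_{z_d}.$$
    The covariant derivative of one of these fields along another is again one of them, or zero. So $(\nabla,1)$ is a frame on the whole of
    $(M',E)$, and lemma \ref{Comparison} turns it into the required lattice.

    \textbf{2. The case (\ref{Nonabelian}):} Cover $U$ by $U_1=\Spec\Oh[1/s]$ and $U_2=\Spec\Oh[1/t]$. We claim that $\xi$ is injective on
        $$H^1(U,\Oh)=\Oh[1/st]/(\Oh[1/s]+\Oh[1/t]).$$
    Filter this module by the $\Oh$-spans of the classes $s^{-i}t^{-j}$ with $i,j\geq 1$, $i+j\leq m$. Those with $i+j=m$ form a $k$-basis of the
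    $m$-th graded piece. Since $\xi(\Oh)\subset\m$, $\xi(s)=0$ and $\xi(t)\equiv t$ modulo $\m^2$, the operator $\xi$ is $k$-linear on the graded
    piece, and it multiplies $s^{-i}t^{-j}$ by $-j\neq 0$. This proves the claim.

    By lemma \ref{Cohomology} there is a lattice $\Lambda'$ on $M'$ with the base $\nabla$. Suppose it agrees with $\Lambda_\nabla$ on $U$ modulo
    $\hbar^n$. For $n=1$ this is no condition. By (c) we can represent $\Lambda'$ on $U_i$ by a frame $(\nabla,u_i)$, with
        $$u_i=1+\hbar^ng_i+O(\hbar^{n+1}),\qquad g_1-g_2\in\Oh[1/st].$$
    Since $H^1(M',\Oh)=0$, the function $s$ lifts to an endomorphism $x$ of $\Lambda'$. The series $u_ixu_i^{-1}$ has coefficients in $\Oh(U_i)$,
    and by (\ref{Conjugation})
        $$u_1xu_1^{-1}-u_2xu_2^{-1}\equiv-\hbar^{n+1}\xi(g_1-g_2)\pmod{\hbar^{n+2}}.$$
    So $\xi$ annihilates the class of $g_1-g_2$ in $H^1(U,\Oh)$, and this class is zero. Hence there is $g\in K$ with $g_i-g\in\Oh(U_i)$ for
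    $i=1,2$. The lattice $\Lambda'(1-\hbar^ng)$ agrees with $\Lambda_\nabla$ on $U$ modulo $\hbar^{n+1}$, and with $\Lambda'$ on $M'$ modulo
    $\hbar^n$. Repeating this step we obtain the required lattice in the limit.
$\blacksquare$

\subsection{Birational invariance}\label{SubsectionBirational}$\quad$\\
In this subsection we compare two Poisson resolutions of one variety. They need not be dominated by a third Poisson resolution.

\begin{theorem}\label{Birational}
    Let $S$ be a normal variety, whose function field $K$ is a Poisson field. Let $p_i:X_i\rightarrow S$, $i=1,2$, be proper birational morphisms
    from smooth varieties, on which $\pi$ is regular. For each lattice on $X_1$ there is a unique lattice on $X_2$ with the same base and the
    same germs at all prime divisors of $S$. This correspondence preserves morphisms, and it gives an isomorphism
        $$p_{1*}\Q_{X_1}\cong p_{2*}\Q_{X_2}.$$
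\end{theorem}
\textbf{Proof:}
    Choose a closed set $Z\subset S$ of codimension at least two, outside which both $p_i$ are isomorphisms. By (d) a lattice on $S\setminus Z$
    is determined by its germs. By lemmas \ref{Cohomology} and \ref{Vanishing}, restriction from $X_i$ to $S\setminus Z$ is injective on lattices
    and bijective on morphisms, also modulo $\hbar^n$. So it suffices to show, for each $n$, that a lattice $\Lambda$ modulo $\hbar^n$ on
    $S\setminus Z$, that extends to $X_1$, extends to $X_2$. The extensions for different $n$ are then compatible by uniqueness.

    Let $s\in Z$ be a point of codimension two in $S$. The schemes $X_{1,s}$ and $X_{2,s}$ are resolutions of the normal two-dimensional scheme
    $\Spec\Oh_{S,s}$. Each of them is obtained from the minimal resolution by a finite sequence of blow-ups of closed points (\cite{Lip} theorem
    4.1 and corollary 27.3). All schemes in these two sequences are Poisson models, since each of their prime divisors is a divisor on $X_1$ or
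    on $X_2$.

    We go down the first sequence and up the second. At each step we apply lemma \ref{Blowup} over the local ring of the center, and use (e) to
    glue the result to the lattice we already have away from the center. In the end we get a lattice modulo $\hbar^n$ on $X_{2,s}$, that agrees
    with $\Lambda$ outside the fiber over $s$.

    There are finitely many such points $s$. By (e) we conclude that $\Lambda$ extends to $p_2^{-1}(S\setminus Z')$, where $Z'\subset Z$ is closed
    of codimension at least three. By lemmas \ref{Cohomology} and \ref{Vanishing} it extends to $X_2$. The same argument applies over every open
    subset of $S$, and by uniqueness the correspondence commutes with restriction.
$\blacksquare$

Taking $X_2=S$ we get $f_*\Q_X\cong\Q_Y$ for every proper birational Poisson morphism $f:X\rightarrow Y$ of smooth varieties. So quantization
commutes with Poisson blow-ups, whatever the codimension of the center.

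\subsection{Alterations}\label{SubsectionAlterations}$\quad$\\
In this subsection we prove the main result. Let $f:X\rightarrow Y$ be a dominant Poisson morphism between smooth varieties of the same dimension.
We say that a prime divisor $w\subset X$ is \underline{contracted} if its image has codimension at least two. Otherwise its image is dense in a
prime divisor, that we denote by $f(w)$, and subsection \ref{SubsectionLog} gives a pull-back of germs from $f(w)$ to $w$.

\begin{theorem}\label{Main}
    Let $f:X\rightarrow Y$ be a proper, surjective, generically finite Poisson morphism of smooth varieties, with the function fields
    $K\subset K'$.
    \begin{itemize}
    \item[1.] For every lattice $\Lambda$ on $Y$ there is a unique lattice $f^*\Lambda$ on $X$ with the same base, whose germ at each
        non-contracted divisor $w$ is the pull-back of the germ of $\Lambda$ at $f(w)$.
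    \item[2.] The inclusion $K[[\hbar]]\subset K'[[\hbar]]$ maps $\Hom(\Lambda,\Lambda')$ into $\Hom(f^*\Lambda,f^*\Lambda')$.
    \end{itemize}
    Applied over all open subsets of $Y$, this defines a morphism of algebroids
        $$f^*:\Q_Y\rightarrow f_*\Q_X,$$
    that is the pull-back of functions modulo $\hbar$. For a second Poisson alteration $f':X'\rightarrow X$ of smooth varieties we have
    $(ff')^*=f'^*f^*$.
\end{theorem}
\textbf{Proof:}
    The plan is as follows. First we show that everything follows from the existence of $f^*\Lambda$. Then, away from codimension three in $Y$,
    we replace $f$ by a birationally equivalent log \'etale morphism of Poisson varieties. We move the lattice through this replacement by theorem
    \ref{Birational}, and finally we extend it over the part that was removed.

    \textbf{1. Reduction to existence:} Suppose two lattices on $X$ have the same germs at the non-contracted divisors. By (d), modulo $\hbar^n$
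    they differ only along finitely many contracted divisors. So they agree outside $f^{-1}(Z)$, for a closed $Z\subset Y$ of codimension at
    least two. By lemmas \ref{Cohomology} and \ref{Vanishing} they are equal modulo $\hbar^n$, for every $n$. This proves uniqueness.

    Let $x\in\Hom(\Lambda,\Lambda')$. By (\ref{LogHom}) it is a morphism between the germs of $f^*\Lambda$ and $f^*\Lambda'$ at each
    non-contracted divisor. Modulo $\hbar^n$ it can fail to be a morphism only along finitely many divisors, and these are contracted. The same
    two lemmas show that it is a morphism on all of $X$.

    Uniqueness implies that $f^*$ commutes with restriction to open subsets of $Y$, and with the right action. If a divisor $w'$ is not
    contracted by $ff'$, then it is not contracted by $f'$, and $f'(w')$ is not contracted by $f$. So $(ff')^*=f'^*f^*$ follows from uniqueness
    and transitivity of the pull-back of germs.

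    \textbf{2. Resolution of the branch divisor:} Let $D\subset Y$ be the reduced sum of the prime divisors $v$, over which some valuation $w$ of
    $K'$ is ramified. Since $f$ is proper, such a $w$ has a center on $X$. This center dominates $v$, so it is a divisor. By lemma
    \ref{Ramification}, $\pi$ is logarithmic along every component of $D$.

    There are finitely many points $y\in Y$ of codimension two, where $D$ is not snc. Over $\Spec\Oh_{Y,y}$ we repeatedly blow up the closed
    points, where the reduced total transform of $D$ is not snc. By embedded resolution of curves on an excellent regular surface this process
    stops. At each center the reduced total transform has multiplicity at least two. So by lemma \ref{Resolution} and induction every scheme in
    the process is a Poisson model, and $\pi$ is logarithmic along all components of the total transform.

    Now we spread out these blow-ups. There are a closed set $Z\subset Y$ of codimension at least three, with the complement $Y^\circ$, and a
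    projective birational morphism $\widetilde{Y}\rightarrow Y^\circ$ with the following properties. It is an isomorphism outside $D$, its
    exceptional divisors are those just constructed, $\widetilde{Y}$ is smooth, and the reduced preimage $\widetilde{D}$ of $D$ is snc. Thus
    $(\widetilde{Y},\widetilde{D})$ is a logarithmic model of $K$.

    \textbf{3. A log \'etale model of $f$:} The normalization of $\widetilde{Y}$ in $K'$ is \'etale outside $\widetilde{D}$, by purity of the
    branch locus. By Abhyankar's lemma, a normal finite cover of a smooth variety, that is unramified outside a normal crossings divisor, is a
    toroidal embedding, and the covering map is toroidal (\cite{ADK} lemma 3.3). Every toroidal embedding has a projective toroidal resolution
    with snc boundary (\cite{ADK} 2.5.2). So we get a smooth variety $W$ with the function field $K'$, an snc divisor $D_W$, and a proper
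    toroidal morphism
        $$g:(W,D_W)\rightarrow(\widetilde{Y},\widetilde{D}).$$
    In suitable formal coordinates $g$ is monomial, and the matrix of exponents is square and non-degenerate. Hence
    $g^*\Omega^1_{\widetilde{Y}}(\log\widetilde{D})=\Omega^1_W(\log D_W)$. It follows that $\pi$ is a section of $\wedge^2T_W(-\log D_W)$. So
    $(W,D_W)$ is a logarithmic model of $K'$, and $g$ is log \'etale.

    \textbf{4. Construction of $f^*\Lambda$:} Let $S$ be the normalization of $Y^\circ$ in $K'$, and $X^\circ:=f^{-1}(Y^\circ)$. We have a
    commutative diagram, in which the horizontal arrows are proper and birational:
        $$\begin{array}{ccccc}
        W&\longrightarrow&S&\longleftarrow&X^\circ\\
        {\scriptstyle g}\downarrow\phantom{\scriptstyle g}&&\downarrow&&\\
        \widetilde{Y}&\longrightarrow&Y^\circ&&
        \end{array}$$
    By theorem \ref{Birational} the lattice $\Lambda|_{Y^\circ}$ corresponds to a lattice $\widetilde{\Lambda}$ on $\widetilde{Y}$. Since $g$ is
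    log \'etale, we have the lattice $g^*\widetilde{\Lambda}$ on $W$. By theorem \ref{Birational}, applied now over $S$, it corresponds to a
    lattice on $X^\circ$. Since $Z$ has codimension at least three, lemmas \ref{Cohomology} and \ref{Vanishing} extend this lattice to $X$. We
    define $f^*\Lambda$ to be the extension.

    It remains to check the germs. Let $w\subset X$ be a non-contracted divisor and $v=f(w)$. Then $v$ is a divisor of $Y^\circ$, and $w$ is a
    divisor of $S$. So the two applications of theorem \ref{Birational} do not change the germs at $v$ and at $w$. The morphism $g$ maps the
    strict transform of $w$ onto that of $v$, and by subsection \ref{SubsectionLog} it acts there by the pull-back of germs.
$\blacksquare$

The theorem has content even for $X$ alone. If $Y$ is affine, it carries a lattice $\Lambda$, and the endomorphisms of $f^*\Lambda$ form a sheaf
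of algebras on $X$. So the canonical quantization of a smooth Poisson alteration of a smooth affine variety is always represented by a sheaf of
algebras, also when $H^2(X,\Oh)\neq 0$. All functions coming from $Y$ lift to global sections of this sheaf, also when $H^1(X,\Oh)\neq 0$.

\subsection{Homomorphisms of star product algebras}\label{SubsectionAffine}$\quad$\\
In this subsection we return to the question about algebras, that was asked in the introduction. First we show that properness is not needed when
the fibers are finite.

\begin{proposition}\label{QuasiFinite}
    The conclusions of theorem \ref{Main} hold also in the class of dominant quasi-finite Poisson morphisms of smooth varieties.
\end{proposition}
\textbf{Proof:}
    Let $f:X\rightarrow Y$ be such a morphism. No divisor is contracted, so uniqueness, the statement on morphisms, and the composition law can be
    checked on germs, where we know them. By uniqueness, existence of $f^*\Lambda$ modulo $\hbar^{n+1}$ is a local question on $X$.

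    Suppose $f^*\Lambda$ exists modulo $\hbar^n$. Near a closed point $x\in X$ choose any lift of it modulo $\hbar^{n+1}$. At each divisor $w$
    the prescribed germ differs from the germ of this lift by an element $c_w\in K'/\Oh_w$. Almost all $c_w$ are zero, by (d) and because
    $f^*\Lambda$ exists where $f$ is \'etale. We can correct the lift near $x$ exactly when the class of $(c_w)$ vanishes in
        $$C_x:=\operatorname{coker}\Big(K'\rightarrow\underset{w\ni x}{\bigoplus}K'/\Oh_w\Big).$$

    A quasi-finite morphism is finite locally in the \'etale topology (\cite{EGA} 18.12.1). That is, there are an \'etale morphism
    $Y_1\rightarrow Y$ and an open subset $X_1\subset X\times_YY_1$, that contains a point $x_1$ over $x$ and is finite over $Y_1$. We may take
    $Y_1$ and $X_1$ connected, and then $X_1\rightarrow Y_1$ is a Poisson alteration of smooth varieties.

    Pull $\Lambda$ back to $Y_1$, and then to $X_1$ by theorem \ref{Main}. By transitivity, the germs of the resulting lattice are the pull-backs
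    of the germs prescribed on $X$. Therefore $(c_w)$ becomes zero in $C_{x_1}=\Oh_{X_1,x_1}\otimes_{\Oh_{X,x}}C_x$. Since $\Oh_{X_1,x_1}$ is
    faithfully flat over $\Oh_{X,x}$, it is zero in $C_x$.
$\blacksquare$

For a smooth Poisson domain $A$, with a chosen connection $\nabla_A$ that is regular on $\Spec A$, we write $\Lambda_A:=\Lambda_{\nabla_A}$.
Then $A_\hbar:=\End(\Lambda_A)$ is $A[[\hbar]]$ with Kontsevich's star product.

\begin{theorem}\label{Affine}
    Let $\phi_0:A\rightarrow B$ be an injective Poisson homomorphism of smooth $\C$-domains, such that $\Spec B\rightarrow\Spec A$ has finite
    fibers. There are differential operators $\phi_n:A\rightarrow B$, such that
        $$\phi=\phi_0+\hbar\phi_1+\hbar^2\phi_2+...:A_\hbar\rightarrow B_\hbar$$
    is a homomorphism of unital algebras. It is canonical up to conjugation by an element of $1+\hbar B[[\hbar]]$, and up to such conjugation it
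    is compatible with composition.

    If $A=B^G$ for a finite group $G$ of Poisson automorphisms, the action of $G$ lifts to $B_\hbar$, so that $\phi$ identifies $A_\hbar$ with
    $(B_\hbar)^G$.
\end{theorem}
\textbf{Proof:}
    Let $f$ be the morphism of spectra. By proposition \ref{QuasiFinite} and (c) we have $f^*\Lambda_A=\Lambda_Bu$ for a special morphism
    $u:\nabla_A\rightarrow\nabla_B$ in $\Q(K')$. Put
        $$\phi(a):=uau^{-1}.$$
    This is a unital homomorphism, it is given by differential operators, and it reduces to $\phi_0$. It maps $A[[\hbar]]$ into $B[[\hbar]]$,
    because $\End(\Lambda_A)\subset\End(f^*\Lambda_A)=u^{-1}B_\hbar u$. The morphism $u$ is unique up to composition on the left with an element
    of $1+\hbar B[[\hbar]]$. If $f'$ is a second such morphism and $f'^*\Lambda_B=\Lambda_Cu'$, then $(ff')^*\Lambda_A=\Lambda_Cu'u$, and this is
    the composition law.

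    Suppose $A=B^G$. By proposition \ref{Category} the group $G$ acts on $\Q(K')$, and it fixes $\nabla_A$. By uniqueness it fixes
    $f^*\Lambda_A$, so it acts on $\End(f^*\Lambda_A)\cong B_\hbar$. The invariants are $\End(f^*\Lambda_A)\cap K[[\hbar]]$. They contain
    $A[[\hbar]]$, and the lowest coefficient of each invariant lies in $B\cap K=A$. Subtracting lowest terms one after another, we see that the
    invariants are exactly $A[[\hbar]]$.
$\blacksquare$

For example, let $(p,q):\C^2\rightarrow\C^2$ be any finite polynomial map, and let $h$ be any polynomial vanishing on its branch curve. The bracket
$\{p,q\}=h(p,q)$ is logarithmic along this curve, so it extends to a polynomial bracket on the source. By theorem \ref{Affine} the polynomials
$p,q$ have quantum corrections, that satisfy the commutation relation of Kontsevich's quantization of $h$. This holds for all singularities of
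the map.

In the language of \cite{GS} and \cite{Bor}, the two star products and the map $\phi$ are a formal solution of the Maurer-Cartan equation in the
deformation complex of $\phi_0$. Comparing commutators at the first order shows that such a solution can exist only if $\phi_0$ preserves the
brackets. For a dominant quasi-finite morphism of smooth affine Poisson varieties, this first obstruction is therefore the only one.

\end{document}
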